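\documentclass[10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defth}[theorem]{Definition-Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ee}{\mathsf e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\title{Path integral for the Einstein--Hilbert action\\ in the conformal sector of $4d$ quantum gravity}
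\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a non-perturbative construction of the Antoniadis--Mottola model, that is, four-dimensional Liouville theory with an Einstein--Hilbert term. It covers every closed four-manifold whose Paneitz operator is positive modulo constants, every anomaly coefficient $Q^2>49/6$, and Newton couplings of any size and either sign. The limit does not depend on the mollifier, has the same Weyl anomaly as Liouville theory, and scales with the exponents predicted by Antoniadis, Mazur and Mottola. To our knowledge, all earlier constructions omit the Einstein--Hilbert term. This term is classically unbounded, and we show that it makes the measure singular with respect to the Gaussian one. The main probabilistic estimate bounds, at the level of exponential moments, the number of cells of large quantum size by the total mass of Gaussian multiplicative chaos.
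\end{abstract}

{\footnotesize
\noindent{\bf Key words or phrases:} $4d$ quantum gravity, Einstein--Hilbert action, $Q$-curvature, Gaussian multiplicative chaos, renormalization.

\noindent{\bf MSC 2020 subject classifications:} 81T08, 83C45, 60G60, 53C18.}

\tableofcontents

\section{Introduction and motivations}

This paper constructs a random conformal metric on a four-manifold, weighted by the Einstein--Hilbert action. Let $(M,g)$ be a closed Riemannian four-manifold with scalar curvature $R_g$. For a conformal metric $\hat g=e^{2\omega}g$ one has
\begin{equation}\label{classical}
\int_M R_{\hat g}\,{\rm dv}_{\hat g}=\int_M e^{2\omega}(R_g-3\Delta_g\omega)\,{\rm dv}_g=\int_M e^{2\omega}(R_g+6|\nabla\omega|^2)\,{\rm dv}_g .
\end{equation}
The Euclidean action of general relativity is a negative multiple of \eqref{classical}. It is therefore unbounded from below, even at fixed volume. This is the \textbf{conformal factor problem} of Gibbons, Hawking and Perry \cite{GHP}.

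Antoniadis and Mottola \cite{AM} proposed to quantize the conformal factor with the help of the fourth order action induced by the trace anomaly \cite{Rie}. Writing $P_g$ for the Paneitz operator and $\cQ_g$ for the $Q$-curvature, their model is the formal integral
\begin{equation}\label{formal}
\int F(\phi)\exp\Big(-\frac1{16\pi^2}\int_M\big(\phi P_g\phi+2Q\cQ_g\phi\big){\rm dv}_g+\lambda\cR(\phi)-\mu\cV(\phi)\Big)\mathcal D\phi ,
\end{equation}
in which the quantum volume and the quantum total scalar curvature are
\[
\cV(\phi)=\int_Me^{\gamma\phi}\,{\rm dv}_g,\qquad \cR(\phi)=\int_Me^{\beta\phi}(-\Delta_g\phi+\mathsf bR_g)\,{\rm dv}_g .
\]
The parameter $\lambda$ is proportional to the inverse of Newton's constant, and $\mu$ is the cosmological coupling. Background independence leads to the values
\begin{equation}\label{params}
Q=\frac\gamma2+\frac4\gamma=\frac\beta2+\frac2\beta,\qquad \mathsf b=\frac2{3\beta}+\frac\beta{36},
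\end{equation}
where $\gamma<\sqrt8$ and $\beta<2$. When $Q\to\infty$ with $\phi=Q\omega$, the functional $\frac3Q\cR$ reduces to \eqref{classical}. The papers \cite{AM,AMM} found the exponents $\gamma,\beta$, showed in perturbation theory that a counterterm $\lambda^2\int e^{2\beta\phi}$ is needed, and predicted that Newton's constant scales as the power $\beta/\gamma$ of the volume. The quantum scalar curvature was later studied algebraically by Hamada \cite{Ha}.

For $\lambda=0$, \eqref{formal} is the four-dimensional Liouville theory of \cite{LO}. Following the two-dimensional work \cite{DKRV}, it was constructed by Cercl\'e on the sphere \cite{Ce}, and by Dello Schiavo, Herry, Kopfer and Sturm on general admissible manifolds \cite{DHKS}. Its semiclassical limit was recently obtained in \cite{GKS}. In that case the interaction is a Gaussian multiplicative chaos (GMC for short), so it is a positive random variable and the theory has a density with respect to a Gaussian measure. We know of no construction with $\lambda\ne0$, even for small $\lambda$ on the flat torus.

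Two difficulties appear when $\lambda\neq0$. First, $\cR$ is not a random variable: after Wick ordering, its variance with cutoff $\eps$ still diverges like $\eps^{-\beta^2}$. Second, $\cR$ has no sign and grows exponentially with the field, so the quadratic part of the action cannot control it.

Our main result, Definition-Theorem \ref{main}, constructs \eqref{formal} for all $\lambda\in\R$ and all $\gamma\in(0,\sqrt6)$, and proves that it is independent of the background metric up to the Liouville anomaly. On manifolds of negative total $Q$-curvature the measure is finite as soon as $\mu>\mu_*|\lambda|^{\gamma/\beta}$. Under a weaker condition on the total $Q$-curvature, it is finite for all $\lambda,\mu$ once the volume is confined to a compact subset of $(0,\infty)$. In this sense the anomaly removes the conformal factor problem, without any rotation of the contour of integration.

\medskip
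The proof has three components.
\begin{itemize}
\item[(1)] We compute the effective action at each scale up to order $\lambda^2$, and show that it is exactly Weyl covariant once the cutoff is removed. For the martingale formulation of such expansions, see \cite{LRV2}.
\item[(2)] We switch the effective action off, at stopping times, in the cells where the local coupling is not small. The technique of freezing a chaos martingale where the field is large, so as to bound its bracket, is taken from \cite{LRV1}. What remains defines a Girsanov transform. It plays the role of the drift measure used by Barashkov and Gubinelli \cite{BG} for $\Phi^4_3$.
\item[(3)] The error made in (2) is bounded by a weighted count of cells over all scales. We prove that the volume controls the exponential moments of this count (Theorem \ref{count}). This is where stability comes from.
\end{itemize}

Let us state what is not covered. In terms of the anomaly coefficient our range is $Q^2>49/6$, whereas the volume exists for $Q^2>8$. In the window $8<Q^2\le49/6$, power counting calls for a counterterm of order $\lambda^3$, which is absent from the action of \cite{AMM}, and we prove nothing there. As in \cite{AM,AMM}, the conformal class is fixed. On the sphere we obtain a $\sigma$-finite measure and do not divide by the M\"obius group.

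\subsection*{Organization of the paper}
Section \ref{sec:back} collects the geometric background. Section \ref{sec:main} states the main result and reduces it to Theorem \ref{tech}, in which the zero mode is not integrated. Section \ref{sec:eff} studies the effective action. Section \ref{sec:conv} proves convergence from the counting estimate, which is established in Section \ref{sec:count}. Singularity is proved in Section \ref{sec:sing}.

\section{Background and notations}\label{sec:back}

\subsection{Convention and notations}
Throughout, $M$ is a closed connected four-manifold, $\gamma\in(0,\sqrt6)$, and $Q,\beta,\mathsf b$ are given by \eqref{params}. Thus $\beta^2<2/3$ and $\beta\gamma<2$. The function $\alpha\mapsto\alpha Q-\alpha^2/2$ exceeds $4$ exactly on $(\gamma,8/\gamma)$. Its values at $2\beta,3\beta,4\beta$ are $4-\beta^2$, $6-3\beta^2$ and $8-6\beta^2$, so
\begin{equation}\label{order}
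2\beta<\gamma<3\beta<4\beta<8/\gamma .
\end{equation}
We write $dx$ for the volume form, $d=d(x,x')$ for the distance and $\Delta\le0$ for the Laplacian of $g$. On a kernel $K(x,x')$, the operators $\Delta$ and $\Delta'$ act on $x$ and $x'$ respectively. In $\Delta K(x,x)$ we differentiate before restricting to the diagonal.

\subsection{Conformal geometry and the Gaussian field}
The Paneitz operator and the $Q$-curvature are
\[
P_g=\Delta^2+\dv\big((2\Ric-\tfrac23R_g\,g)\nabla\big),\qquad \cQ_g=\tfrac16\big(-\Delta R_g+R_g^2-3|\Ric|^2\big).
\]
For $\hat g=e^{2\omega}g$ one has $P_{\hat g}=e^{-4\omega}P_g$, $\cQ_{\hat g}=e^{-4\omega}(\cQ_g+P_g\omega)$ and
\begin{equation}\label{conf}
e^{2\omega}R_{\hat g}=R_g-6\Delta\omega-6|\nabla\omega|^2,\qquad e^{2\omega}\Delta_{\hat g}=\Delta+2\nabla\omega\cdot\nabla .
\end{equation}
Hence $\kappa:=\frac1{8\pi^2}\int\cQ_g\,dx$ is a conformal invariant. We assume that $g$ is \emph{admissible}: $P_g\ge0$ and its kernel consists of the constants. Examples are the sphere ($\kappa=2$), $\mathbb{CP}^2$ ($\kappa=3/2$), Ricci-flat manifolds ($\kappa=0$) and $S^2\times T^2$ ($\kappa<0$), see \cite{DHKS}.

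Let $X_g$ be the centered Gaussian field with zero mean on $M$ whose covariance $G_g$ is the kernel of $8\pi^2P_g^{-1}$. The free part of \eqref{formal} is the measure on $H^{-1}(M)$
\[
\mathbf m_g(F):=\int_\R\E\Big[F(c+X_g)\exp\Big(-\frac Q{8\pi^2}\int\cQ_g\,(c+X_g)\,dx\Big)\Big]dc .
\]
We omit the usual determinant prefactor, which does not depend on the field. The ``law'' of $c+X_g$ depends only on the conformal class, so the Cameron--Martin formula gives
\begin{equation}\label{freeweyl}
\mathbf m_{\hat g}(F)=e^{\mathcal S(\omega)}\,\mathbf m_g\big(F(\cdot-Q\omega)\big),\qquad \mathcal S(\omega):=\frac{Q^2}{16\pi^2}\int(\omega P_g\omega+2\cQ_g\omega)\,dx .
\end{equation}

We use the classical bounds for parabolic equations \cite{Ei,Gr}. For $s\le1$ and derivatives of any order $k$ in $(x,x')$,
\begin{equation}\label{heat}
|\nabla^ke^{-sP_g}(x,x')|\le C_k\,s^{-1-k/4}\exp\big(-(d/s^{1/4})^{4/3}/C_k\big).
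\end{equation}
Moreover, in normal coordinates dilated by $s^{-1/4}$, the kernel $s\,e^{-sP_g}$ converges smoothly as $s\to0$ to the kernel of $e^{-\Delta^2}$ on $\R^4$, uniformly in the base point. From GMC theory \cite{Ka,RV} we need two facts. For a parameter $\gamma'<\sqrt8$ the total mass is almost surely positive, and its approximations are bounded in $L^p$ for $1<p<8/\gamma'^2$.

The next three lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{green}
The function $h=G_g+\ln d$ is $C^2$ near the diagonal. Off the diagonal it satisfies $|\nabla^kh|\le C_kd^{2-k}$ for $k\ge2$.
\end{lemma}

\begin{lemma}\label{dist}
Let $H=\ln(d_{\hat g}/d_g)$ with $\hat g=e^{2\omega}g$. On the diagonal, with derivatives in the first variable, $H=\omega$, $\nabla H=\frac12\nabla\omega$ and $\Delta H=\frac13\Delta\omega-\frac16|\nabla\omega|^2$.
\end{lemma}

\subsection{Regularization}
Let $\rho$ be a smooth, radial, compactly supported probability density on $\R^4$, and put $\Lambda=-\rho*\rho*\ln|\cdot|$. We dilate $\rho$ so that $\Lambda(0)=0$. Define
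\[
\rho_\eps\phi(x)=\int_{T_xM}\rho(v)\,\phi(\exp_x\eps v)\,dv .
\]
This operator preserves constants. Its kernel has range $O(\eps)$ and $k$-th derivatives $O(\eps^{-4-k})$. In a local frame it is an average of compositions with maps close to the identity. It is therefore uniformly bounded on $H^2$ and, locally, on each $C^k$, and it converges strongly to the identity on $C^k$. Near the diagonal set $L_\eps=-(\rho_\eps\otimes\rho_\eps)\ln d$.

\begin{lemma}\label{moll}
Let $v=\exp_x^{-1}x'$ and $d_\eps=d+\eps$. Then
\begin{gather*}
L_\eps=-\ln\eps+\Lambda(v/\eps)+O(d_\eps^2),\qquad \Delta L_\eps,\ \Delta'L_\eps=\eps^{-2}(\Delta\Lambda)(v/\eps)+O(1),\\
\Delta\Delta'L_\eps=\eps^{-4}(\Delta^2\Lambda)(v/\eps)+O(d_\eps^{-2}).
\end{gather*}
On the diagonal, $\nabla L_\eps=O(\eps)$ and $\Delta L_\eps=\eps^{-2}\Delta\Lambda(0)+b_\rho R_g+O(\eps)$, where $b_\rho$ depends only on $\rho$.
\end{lemma}

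Finally set $\mathsf k=e^{\beta^2\Lambda}\big(\beta^2(\Delta\Lambda)^2+\Delta^2\Lambda\big)$. Since $\mathsf k(v)\sim4\beta^2|v|^{-4-\beta^2}$ at infinity,
\begin{equation}\label{ktail}
\int_{|v|>s}\mathsf k\sim8\pi^2s^{-\beta^2}\qquad(s\to\infty).
\end{equation}

\section{Defining the path integral for Einstein--Hilbert+Liouville actions}\label{sec:main}

The counterterms involve three constants, which depend only on $\gamma$ and $\rho$:
\[
\mathsf c_1=\beta\Delta\Lambda(0),\qquad \mathsf c_2=\mathsf b+\beta b_\rho,\qquad \mathsf c_3=\int_{\R^4}\mathsf k .
\]
The regularized volume, total curvature and interaction are the local functionals
\begin{gather*}
\cV^\eps=\int\eps^{\gamma^2/2}e^{\gamma\rho_\eps\phi}\,dx,\qquad
\cR^\eps=\int\eps^{\beta^2/2}e^{\beta\rho_\eps\phi}\big(-\Delta\rho_\eps\phi+\mathsf c_1\eps^{-2}+\mathsf c_2R_g\big)dx,\\
\cW^\eps=\lambda\cR^\eps-\frac{\lambda^2}2\,\mathsf c_3\int\eps^{\beta^2}e^{2\beta\rho_\eps\phi}\,dx .
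\end{gather*}
We record the field together with its volume, as a point $(\phi,V)$ of $\mathcal X=H^{-1}(M)\times[0,\infty)$, and set
\[
\langle F\rangle^\eps_{g,\lambda,\mu}:=\mathbf m_g\Big(F(\phi,\cV^\eps)\,e^{\cW^\eps-\mu\cV^\eps}\Big).
\]

\begin{defth}[Quantum Einstein--Hilbert--Liouville theory]\label{main}
Let $g$ be admissible, $\gamma\in(0,\sqrt6)$ and $\lambda,\mu\in\R$. There is a nonzero measure $\langle\cdot\rangle_{g,\lambda,\mu}$ on $\mathcal X$, finite on bounded sets and independent of $\rho$, such that
\begin{equation}\label{limit}
\lim_{\eps\to0}\langle F\rangle^\eps_{g,\lambda,\mu}=\langle F\rangle_{g,\lambda,\mu}
\end{equation}
for every bounded continuous $F$ with bounded support. It has the following properties.
\begin{description}
\item[1) Weyl anomaly.] If $\hat g=e^{2\omega}g$, then $\langle F\rangle_{\hat g,\lambda,\mu}=e^{\mathcal S(\omega)}\langle F(\phi-Q\omega,V)\rangle_{g,\lambda,\mu}$.
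\item[2) Finite mass.] There is $\mu_*=\mu_*(g,\gamma,\rho)\in(0,\infty)$ such that the following holds whenever $\mu>\mu_*|\lambda|^{\gamma/\beta}$. If $\kappa<0$, the total mass is finite and \eqref{limit} holds for all bounded continuous $F$. If $Q\kappa<8/\gamma$, the set $\{V>v\}$ has finite mass for every $v>0$.
\item[3) Scaling.] For $a\in\R$, $\langle F\rangle_{g,\lambda,\mu}=e^{-Q\kappa a}\langle F(\phi+a,e^{\gamma a}V)\rangle_{g,e^{\beta a}\lambda,e^{\gamma a}\mu}$.
\item[4) Singularity.] If $\lambda\ne0$, the marginal of $\phi$ is singular with respect to $\mathbf m_g$, and hence with respect to Liouville theory.
\end{description}
\end{defth}

\subsection{Volume dependence and critical exponents}
Suppose that $Q\kappa<8/\gamma$. Changing $\mu$ multiplies the measure by an exponential of $V$. So, by item 2), $Z(\lambda;A):=\langle\ind_{V\in A}\rangle_{g,\lambda,0}$ is finite for every compact $A\subset(0,\infty)$ and \emph{every} real $\lambda$. By item 3),
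\[
Z(\lambda;vA)=v^{-Q\kappa/\gamma}Z(\lambda v^{\beta/\gamma};A),\qquad \frac\beta\gamma=\frac{1-\sqrt{1-4/Q^2}}{1-\sqrt{1-8/Q^2}} .
\]
This is the integrated form of the scaling law \cite[(22)--(26)]{AMM}, with $\kappa$ in place of the Euler number; the two agree on conformally flat manifolds. The exponents called $\beta_0,\beta_2$ there are $\gamma Q,\beta Q$.

\subsection{Proof of Definition-Theorem \ref{main} using Theorem \ref{tech}}
Fix an admissible metric $g_0$. Let $X$ be the sum of $X_{g_0}$ and an independent standard Gaussian constant, so that its covariance is $G=G_{g_0}+1$. For $g$ conformal to $g_0$ and $\psi\in C^\infty(M)$, set
\[
\nu^\eps_{g,\psi}(F):=\E\Big[F(\psi+X,\cV^\eps)\,e^{\cW^\eps-\mu\cV^\eps}\Big],
\]
where the functionals are those of the metric $g$, evaluated at $\psi+X$.

\begin{theorem}\label{tech}
Let $\alpha\in(\gamma,8/\gamma)$. There is $\mu_*>0$, independent of $\psi$, such that the following holds for $\mu>\mu_*|\lambda|^{\gamma/\beta}$.
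\begin{itemize}
\item[(i)] As $\eps\to0$, $\nu^\eps_{g,\psi}$ converges weakly to a nonzero finite measure $\nu_{g,\psi}$ which does not depend on $\rho$. Moreover $\nu_{e^{2\omega}g,\psi-Q\omega}(F)=\nu_{g,\psi}(F(\phi-Q\omega,V))$. (When two metrics or mollifiers are compared, $\mu_*$ may depend on both.)
\item[(ii)] For $v>0$ there is $C'$ such that, for all small $\eps$ and all $c\ge0$,
\[
\nu^\eps_{g,\psi+c}(1)\le C'e^{-c^{3/2}},\qquad \nu^\eps_{g,\psi-c}(1)\le C',\qquad \nu^\eps_{g,\psi-c}(V>v)\le C'e^{-\alpha c}.
\]
\item[(iii)] If $\lambda\neq0$, the marginal of $\phi$ under $\nu_{g_0,0}$ is singular with respect to the law of $X$.
\end{itemize}
\end{theorem}

To deduce Definition-Theorem \ref{main}, take $g_0=g$. The density of $\mathbf m_g$ with respect to the law of $X$ is
\[
\Pi(\phi)=\sqrt{2\pi}\exp\Big(\frac{\bar\phi^2}2-\frac Q{8\pi^2}\int\cQ_g\phi\,dx\Big),
\]
where $\bar\phi$ is the mean of $\phi$. It is positive, continuous and bounded on bounded sets. Apply Theorem \ref{tech} (i), with a large $\mu'$ in place of $\mu$, to the bounded continuous function $F\,\Pi\,e^{(\mu'-\mu)V}$. This gives \eqref{limit} and, together with \eqref{freeweyl}, item 1). Item 4) follows from (iii). Item 3) holds for each $\eps$, by translating $c$.

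For item 2), the Cameron--Martin formula provides a smooth $\psi$ and a constant $C_g$ such that
\[
\langle F\rangle^\eps_{g,\lambda,\mu}=C_g\int_\R e^{-Q\kappa c}\,\nu^\eps_{g,\psi+c}(F)\,dc .
\]
If $\kappa<0$, we conclude from (i), (ii) and dominated convergence. If $Q\kappa<8/\gamma$, choose $\alpha>Q\kappa$. Then (ii) bounds the mass of the open set $\{V>v\}$ uniformly in $\eps$, and the bound passes to the limit. \qed

\section{The effective action up to second order}\label{sec:eff}

\subsection{Brownian decomposition}
Let $\ell_t=\ell_0e^{-t}$, where $\ell_0$ is a small constant, much smaller than the injectivity radii of the metrics considered. Let $T$ be the integer with $\ell_T<\eps\le\ell_{T-1}$. We run through the heat times in $(0,\ell_0^4]$ during the interval $[0,T]$, by setting
\[
\varsigma_t=\begin{cases}\ell_t^4,&t\le T-1,\\ \ell_{T-1}^4(T-t),&T-1\le t\le T,\end{cases}\qquad
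\sigma^0_t=(8\pi^2|\dot\varsigma_t|)^{1/2}e^{-\varsigma_tP_{g_0}/2},\qquad \sigma_t=\rho_\eps\sigma_t^0 .
\]
Let $W$ be a cylindrical Brownian motion on $L^2(M,g_0)$. Let $X_0$ be an independent smooth Gaussian field with covariance $G-8\pi^2\int_0^{\ell_0^4}e^{-sP_{g_0}}ds$, and let $(\cF_t)$ be the filtration they generate. Put
\[
X_t=X_0+\int_0^t\sigma_s^0\,dW_s,\qquad \phi_t=\rho_\eps(\psi+X_t).
\]
We may take $X=X_T$. For $t\le T-1$, the field $X_t$ and its covariance $G_t$ do not depend on $\eps$, $g$ or $\rho$.

From now on, $C$ and the constants implicit in $O(\cdot)$ and $\asymp$ depend only on $g_0,g,\ell_0,\gamma,\rho$, unless stated otherwise. We write $\ee_t(x,z)=\exp(-d(x,z)/(C\ell_t))$, where $C$ may change from line to line. By \eqref{heat}, for each $k$,
\begin{equation}\label{sigma}
|\nabla_x^k\sigma_t(x,z)|\le C_k\,\ell_t^{-2-k}\ee_t(x,z),\qquad \|\sigma_t(x,\cdot)\|_{L^2}^2\ge1/C .
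\end{equation}
For $t\ge T-1$ the first bound is obtained by differentiating the kernel of $\rho_\eps$. The second follows from the first by Cauchy--Schwarz on a ball of radius $C\ell_t$, since $\sigma_t1\asymp\ell_t^2$.

\subsection{Bounds on the first two cumulants}
Let $K=K_t$ be the covariance of $\phi_T-\phi_t$, and define
\[
f_t=\eps^{\beta^2/2}e^{\beta\phi_t+\frac{\beta^2}2K(x,x)},\qquad p_t=-\Delta\phi_t-\beta\Delta K(x,x)+\mathsf c_1\eps^{-2}+\mathsf c_2R_g,\qquad r_t=f_tp_t .
\]
Then $f_t(x)$ and $r_t(x)$ are martingales, and $r_T$ is the integrand of $\cR^\eps$. Set $\cV_t=\E[\cV^\eps|\cF_t]$. For a deterministic function $\chi\in C^1(M)$, set
\[
\cR_t(\chi)=\int\chi r_t\,dx,\qquad \cB_t(\chi)={\rm Var}\big(\cR_T(\chi)\,\big|\,\cF_t\big)-\mathsf c_3\,\E\Big[\int\chi^2f_T^2\,dx\,\Big|\,\cF_t\Big].
\]
We drop $\chi$ when $\chi=1$. By construction,
\begin{equation}\label{mart}
\cB_t(\chi)+\langle\cR(\chi)\rangle_t\ \text{ is a martingale},\qquad \cW^\eps=\lambda\cR_T+\tfrac{\lambda^2}2\cB_T .
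\end{equation}
A Gaussian computation gives
\begin{equation}\label{twopoint}
\E[r_T(x)r_T(x')|\cF_t]=f_t(x)f_t(x')e^{\beta^2K}\big[(p_t(x)-\beta\Delta K)(p_t(x')-\beta\Delta'K)+\Delta\Delta'K\big].
\end{equation}
Hence $\cB_t(\chi)=\mathfrak B_t(\mathbf F,\mathbf F)$ with $\mathbf F=(\chi f_t,\chi r_t)$. Here $\mathfrak B_t$ is the following deterministic symmetric bilinear form on pairs of functions $\mathbf F=(F,E)$ and $\mathbf F'=(F',E')$:
\begin{multline*}
\mathfrak B_t(\mathbf F,\mathbf F')=\iint\Big(k_0\,E(x)E'(x')+k_1\big[E(x)F'(x')+E'(x)F(x')\big]+k_2\,F(x)F'(x')\Big)dx\,dx'\\
-\mathsf c_3\int e^{\beta^2K(x,x)}FF'\,dx,
\end{multline*}
\[
k_0=e^{\beta^2K}-1,\qquad k_1=-\beta e^{\beta^2K}\Delta'K,\qquad k_2=e^{\beta^2K}(\beta^2\Delta K\,\Delta'K+\Delta\Delta'K).
\]
We measure a pair by the function $[\mathbf F]_t=\ell_t^2|F|+\ell_t^3|\nabla F|+\ell_t^4|E|$.

\begin{proposition}\label{bounds}
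For $t\le T$ we have $K_t(x,x)=\ln(\ell_t/\eps)+O(1)$ and
\begin{equation}\label{first}
f_t\asymp\ell_t^{\beta^2/2}e^{\beta\phi_t},\qquad |\nabla\ln f_t-\beta\nabla\phi_t|\le C\ell_t^{-1},\qquad |p_t+\Delta\phi_t|\le C\ell_t^{-2},
\end{equation}
\begin{equation}\label{second}
|\mathfrak B_t(\mathbf F,\mathbf F')|\le C\int\ell_t^{-4}\,[\mathbf F]_t(x)\,\sup_{x'}\big\{\ee_t(x,x')[\mathbf F']_t(x')\big\}\,dx .
\end{equation}
\end{proposition}

\begin{proof}
Write $\ell=\ell_t$. If $d\ge\ell$ or $t\ge T-1$, then \eqref{sigma} gives $|\nabla^kK|\le C\ell^{-k}\ee_t$ for $k\le4$. This settles the case $t\ge T-1$.

Let $t\le T-1$ and $d\le\ell$. Then $K=L_\eps+h_t^\eps$, where
\[
h_t:=G-G_t+\ln d,\qquad h^\eps_t:=(\rho_\eps\otimes\rho_\eps)h_t .
\]
The function $G-G_g$ is smooth, and $|\nabla^kG_t|\le C\ell^{-k}$ for $1\le k\le4$. Also $G-G_t=O(1)$ when $d=\ell$. Lemma \ref{green} therefore yields
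\[
h^\eps_t=\ln\ell+O(1),\qquad |\nabla h^\eps_t|\le C\ell^{-1},\qquad |\nabla^2h_t^\eps|\le C\ell^{-2},\qquad |\Delta\Delta'h^\eps_t|\le C\ell^{-2}d_\eps^{-2}.
\]
For the last bound, when $d\le C\eps$, let one Laplacian act on the kernel of $\rho_\eps$. With Lemma \ref{moll} and the choice of $\mathsf c_1$, this proves the estimate on $K(x,x)$ and \eqref{first}. It also gives, for $j=0,1,2$ and $d\le\ell$,
\[
|k_j|\le C(\ell/d_\eps)^{\beta^2}d_\eps^{-2j},\qquad k_2=e^{\beta^2K(x,x)}\eps^{-4}\mathsf k(v/\eps)+O\big((d_\eps/\ell)^{1-\beta^2}d_\eps^{-4}\big).
\]
Since $dx'=(1+O(d^2))dv$ and $\beta^2<1$, we obtain for $\eps\le s\le\ell$
\begin{equation}\label{cancel}
\int_{d\le s}k_2\,dx'-\mathsf c_3e^{\beta^2K(x,x)}=-e^{\beta^2K(x,x)}\int_{|v|>s/\eps}\mathsf k+O\big((s/\ell)^{1-\beta^2}\big).
\end{equation}
For $s=\ell$ this is $O(1)$, by \eqref{ktail}. In the $k_2$ term of $\mathfrak B_t$, write $F'(x')=F'(x)+(F'(x')-F'(x))$ on $\{d\le\ell\}$. The first part combines with the counterterm through \eqref{cancel}. For the second part use $\int_{d\le\ell}|k_2|\,d\,dx'\le C\ell$. All the remaining kernels are integrable, with $\int|k_j|\,dx'\le C\ell^{4-2j}$ and decay $\ee_t$. This proves \eqref{second}.
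\end{proof}

\subsection{Removing the cutoff and Weyl covariance}

\begin{proposition}\label{weyl}
Fix $t$ and a realization of $X_t$. As $\eps\to0$, the quantities $\cV_t,\cR_t,\cB_t$ converge to limits $\cV_t^0,\cR_t^0,\cB_t^0$. These limits do not depend on $\rho$, and they are unchanged when $(g,\psi)$ is replaced by $(e^{2\omega}g,\psi-Q\omega)$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $t$, $\psi$ and $X_t$. Put $\varphi=\psi+X_t$. We have $h^\eps_t\to h_t$ in $C^2$. By Lemma \ref{moll}, $\cV_t\to\int e^{\gamma\varphi+\gamma^2h_t(x,x)/2}dx$, and $f_t,p_t$ converge uniformly to
\[
f^0_t=e^{\beta\varphi+\frac{\beta^2}2h_t(x,x)},\qquad p_t^0=-\Delta\varphi-\beta\Delta h_t(x,x)+\mathsf bR_g .
\]
Set $r_t^0=f_t^0p_t^0$. For $x\ne x'$, let $\Gamma$ be the right side of \eqref{twopoint} with $f^0_t$, $p^0_t$ and $K=G-G_t$. Split $\mathfrak B_t$ at distance $s$, use \eqref{cancel} and \eqref{ktail}, and let $\eps\to0$ and then $s\to0$. This shows that $\cB_t$ converges to
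\begin{equation}\label{fp}
\cB_t^0=\lim_{s\to0}\Big(\iint_{d>s}\Gamma\,dx\,dx'-8\pi^2s^{-\beta^2}\int A\,dx\Big)-(\cR^0_t)^2,\qquad A:=(f^0_t)^2e^{\beta^2h_t(x,x)} .
\end{equation}
None of these expressions involves $\rho$.

We mark with a hat the objects attached to $(e^{2\omega}g,\psi-Q\omega)$. Then $\hat\varphi=\varphi-Q\omega$ and $\hat h_t=h_t+H$. By \eqref{params} and Lemma \ref{dist}, $\hat\cV^0_t=\cV^0_t$ and $\hat f^0_t=e^{-2\omega}f^0_t$.

At $x'=x$, the gradient of $x\mapsto\varphi(x)+\beta h_t(x,x')$ is $\beta^{-1}\nabla\ln f_t^0$, by symmetry of $h_t$. For the hatted function it is $\beta^{-1}(\nabla\ln f_t^0-2\nabla\omega)$. Thus \eqref{conf} and Lemma \ref{dist} give
\[
e^{2\omega}\hat p^0_t-p^0_t=\Big(Q-\frac\beta3-6\mathsf b\Big)\Delta\omega+\Big(\frac\beta6+\frac4\beta-6\mathsf b\Big)|\nabla\omega|^2-\frac2\beta\nabla\omega\cdot\nabla\ln f^0_t .
\]
The two brackets equal $-2/\beta$ and $0$. Hence
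\begin{equation}\label{divergence}
e^{4\omega}\hat r^0_t=r^0_t-\tfrac2\beta\dv(f^0_t\nabla\omega),
\end{equation}
and in particular $\hat\cR^0_t=\cR^0_t$.

Off the diagonal, $\Gamma$ is the limit of $\E[r^0_u(x)r^0_u(x')|\cF_t]$ as $u\to\infty$, because $G_u\to G$ smoothly there. Apply \eqref{divergence} at time $u$ in each variable and let $u\to\infty$. We find that $e^{4\omega(x)+4\omega(x')}\hat\Gamma-\Gamma$ is a divergence in $x$ plus a divergence in $x'$. The first vector field is
\[
-\tfrac2\beta\nabla\omega(x)\,f_t^0(x)\,e^{4\omega(x')}\hat f^0_t(x')\,e^{\beta^2K}\big(\hat p^0_t(x')-\beta\Delta'_{\hat g}K\big),
\]
and the second has the same form. Both are $O(d^{-2-\beta^2})$. By the divergence theorem, the integral of the difference over $\{d>s\}$ is $O(s^{1-\beta^2})$.

It remains to replace $\{d>s\}$ by $\{d_{\hat g}>s\}$. Both $\Gamma$ and $e^{4\omega(x)+4\omega(x')}\hat\Gamma$ are equal to $4\beta^2A(x)d^{-4-\beta^2}+O(d^{-3-\beta^2})$, and $d_{\hat g}=e^{\omega(x)}d\,(1+O(d))$. So the replacement adds
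\[
8\pi^2s^{-\beta^2}\int(e^{\beta^2\omega}-1)A\,dx+O(s^{1-\beta^2}).
\]
This is cancelled by the change in the subtracted term of \eqref{fp}, since $\hat A\,{\rm dv}_{\hat g}=e^{\beta^2\omega}A\,{\rm dv}_g$.
\end{proof}

\section{Convergence and stability: proof of Theorem \ref{tech} (i) and (ii)}\label{sec:conv}

\subsection{Stopping the effective action}
Fix $\bar\lambda>0$ with $|\lambda|\le\bar\lambda$, and a small $\delta\in(0,1)$ to be chosen later. Define the height
\[
y_t(x)=\phi_t(x)-Qt+\beta^{-1}\ln(\bar\lambda/\delta).
\]
By Proposition \ref{bounds} and \eqref{params},
\begin{equation}\label{height}
\bar\lambda\,\ell_t^2f_t\asymp\delta e^{\beta y_t},\qquad \cA_t:=\int\ell_t^{-4}e^{\gamma y_t}dx\asymp(\bar\lambda/\delta)^{\gamma/\beta}\cV_t .
\end{equation}
Thus $\delta e^{\beta y_t}$ is the dimensionless coupling at scale $\ell_t$.

For each integer $0\le n<T$, choose a maximal $\ell_n$-separated subset of $M$. Its points $q$ are the \emph{cells of generation $n$}. Choose also a partition of unity $(\theta_q)$ with $\theta_q$ supported in $D_q=B(q,2\ell_n)$ and $|\nabla\theta_q|\le C/\ell_n$. For $t\in[n,n+1]$ put
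\[
a_q(t)=\sup_{B(q,3\ell_n)}e^{\beta y_t}\cdot\Big(1+\ell_n^2\sup_{B(q,3\ell_n)}|\nabla^2\phi_t|\Big),\qquad a_q=\sup_{t\in[n,n+1]}a_q(t),\qquad \bar a_q=\min(1,a_q).
\]
For $x\in D_q$, Taylor's formula along the gradient gives $\ell_n|\nabla y_t(x)|\le\sup y_t-y_t(x)+\ell_n^2\sup|\nabla^2\phi_t|$, with suprema over $B(q,3\ell_n)$. Together with \eqref{first} this yields
\begin{equation}\label{cell}
\bar\lambda\,[(\theta_qf_t,\theta_qr_t)]_t\le C\delta\,a_q(t)\ind_{D_q}.
\end{equation}

Call $q$ \emph{alive} at time $t\in[n,n+1)$ if $a_q(s)<1$ for all $s\in[n,t]$, and call it \emph{bad} if $a_q\ge1$. Let $\chi_t$ be the sum of the $\theta_q$ over the cells alive at time $t$, and let $\chi_T=\chi_{T-}$. The stopped effective action is
\[
U_t=\lambda\cR_t(\chi_t)+\tfrac{\lambda^2}2\cB_t(\chi_t),
\]
where $\chi_t$ is inserted in the explicit formulas of Section \ref{sec:eff}. For an integer $1\le S\le T$, let $\Omega_S$ be the union of the $D_q$ over the bad cells of generation $S-1$, and put
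\[
N_S=\sum_{q\text{ of generation}<S}\bar a_q^3,\qquad N'_S=\int_{\Omega_S}\ell_S^{-2}e^{\beta y_S}|\Delta\phi_S|\,dx .
\]

The process $\chi_t$ is adapted and has finitely many jumps. By \eqref{mart} and It\^o's formula,
\[
U_t=U_0+\int_0^t\langle u_s+u'_s,dW_s\rangle-\frac12\int_0^t\|u_s\|^2ds+\sum_{0<s\le t}(U_s-U_{s-}).
\]
Here $u_t(z)$ and $u'_t(z)$ are the derivatives of the two terms of $U_t$ with respect to $\phi_t$, in the direction $\sigma=\sigma_t(\cdot,z)$ and with $\chi_t$ held fixed. The derivative of $(f_t,r_t)$ in this direction is $(\beta\sigma f_t,\ \beta\sigma r_t-f_t\Delta\sigma)$. So \eqref{sigma}, \eqref{second} and \eqref{cell} give
\begin{equation}\label{u}
|u_t(z)|\le C\delta\ell_t^{-2}\sum_q\ee_t(z,q)\bar a_q,\qquad |u'_t(z)|\le C\delta^2\ell_t^{-2}\sum_q\ee_t(z,q)\bar a_q^2,
\end{equation}
where the sums run over the current generation.

In particular $u+u'$ is bounded for fixed $\eps$. Let $\mathcal E_t$ be the stochastic exponential of $\int\langle u+u',dW\rangle$, and define the probability measure $\tP=\mathcal E_T\,\P$. By Girsanov's theorem, $\widetilde W=W-\int(u+u')\,dt$ is a Brownian motion under $\tP$, and $\phi_t=\phi_0+\int_0^t\sigma_s\,d\widetilde W_s+Z_t$, where $\dot Z_t=\sigma_t(u_t+u'_t)$ satisfies
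\begin{equation}\label{Z}
\max_{k\le2}\ \ell_t^k|\nabla^k\dot Z_t(x)|\le C\delta\sum_q\ee_t(x,q)\bar a_q\le C\delta .
\end{equation}
For $t\le T-1$ the same bound holds for the drift of $X_t$. Set $\Theta_t=U_t-\ln\mathcal E_t$.

\begin{lemma}\label{error}
Let $S\le T$. If $S<T$, assume that all cells of generation $S$ are alive at time $S$. Then
\[
|\Theta_S|\le C\delta(1+N_S),\qquad |\cW^\eps-U_T|\le C\delta(N_T+N'_T+\cA_T).
\]
If $1\le n<T$ and no cell of generation $\ge n$ is bad, then $\cW^\eps=U_T$ and $|\Theta_T-\Theta_n|\le C(N_T-N_n)$.
\end{lemma}

\begin{proof}
Between jumps, $\dot\Theta=\langle u,u'\rangle+\frac12\|u'\|^2$. By \eqref{u} and H\"older's inequality, $|\dot\Theta|\le C\delta^3\sum_q\bar a_q^3$.

For $\chi\in\{\chi_t,\chi_{t-}\}$, \eqref{cell} and continuity give $\bar\lambda[(\chi f_t,\chi r_t)]_t\le C\delta$ everywhere. Hence $|U_0|\le C\delta$. By \eqref{second}, applied with the difference and the sum of $\chi_t$ and $\chi_{t-}$, a jump is at most $C\delta\ell_t^{-4}$ times the volume of $\{\chi_t\ne\chi_{t-}\}$. At a non-integer time, this set is covered by the $D_q$ of the cells that die at that time. At an integer time $n$, it is covered by those of the bad cells of generation $n-1$ and of the cells of generation $n$ that are not alive at time $n$. Each bad cell is charged at most twice, and contributes $1$ to the count. This proves the bounds on $\Theta$.

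Finally, $\cW^\eps-U_T=\lambda\cR_T(1-\chi_T)-\frac{\lambda^2}2\mathsf c_3\int(1-\chi_T^2)f_T^2$, and $\chi_T=1$ outside $\Omega_T$. We conclude with \eqref{first}, \eqref{height} and $e^{\beta y}+e^{2\beta y}\le2(1+e^{\gamma y})$.
\end{proof}

\subsection{The counting estimate and uniform integrability}
The following theorem is proved in Section \ref{sec:count}.

\begin{theorem}\label{count}
There are $c_0,\delta_0\in(0,1)$, independent of $\psi,\lambda,\bar\lambda,\eps$, such that for $\delta\le\delta_0$ and all integers $1\le S\le T$,
\[
\tE\big[\exp\big(c_0(N_S+N'_S)-\cA_S\big)\big]\le C\exp\big(\|\nabla\psi\|_{C^1}^2\big).
\]
\end{theorem}

We now replace $\psi$ by $\psi+c$ with $c\in\R$. Constants $C'$ may depend on $\psi,\bar\lambda,\mu,\delta$ and on fixed exponents, but not on $\eps,n,c$.

Fix $k\ge4$. Take $\delta$ so small that $kC\delta\le c_0/2$, with $C$ as in Lemma \ref{error}. By \eqref{height} there is $\mu_*=C\delta^{-\gamma/\beta}$ such that $\mu\ge\mu_*\bar\lambda^{\gamma/\beta}$ implies $\mu\cV_t\ge\cA_t$. We assume this inequality from now on. The further smallness conditions on $\delta$ below do not involve $\lambda,\mu,\psi$ or $c$. Write
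\[
e^{\cW^\eps-\mu\cV^\eps}\,\P=\mathcal D\,\tP .
\]
By Lemma \ref{error}, $\mathcal D^k\le C\exp(\frac{c_0}2(N_T+N_T')-3\cA_T)$. Theorem \ref{count} then gives
\begin{equation}\label{UI}
\tE\big[\mathcal D^k\exp(\tfrac{c_0}2N_T+\cA_T)\big]\le C'.
\end{equation}

\begin{lemma}\label{decay}
For $\alpha\in(\gamma,8/\gamma)$, let $\Psi_n^\alpha$ be the sum of the $a_q^{\alpha/\beta}$ over generation $n$. There is $\vartheta=\vartheta(\alpha)>0$ such that, for small $\delta$, $\tE[\Psi^\alpha_n]\le C'e^{\alpha c-2\vartheta n}$. The same holds under $\P$.
\end{lemma}

\begin{proof}
By \eqref{Z}, the drift multiplies $a_q$ by at most $Ce^{C\delta n}$, so it suffices to work under $\P$. The variable $\phi_n(q)$ is Gaussian with variance $n+O(1)$. Consider the oscillation of $\phi_t(x)$ and the supremum of $\ell_n^2|\nabla^2\phi_t(x)|$ over $[n,n+1]\times B(q,3\ell_n)$. By \eqref{sigma}, Sobolev embedding and Doob's inequality they have bounded expectations, and so they have uniform Gaussian tails. H\"older's inequality gives $\E[a_q^{\alpha/\beta}]\le C'e^{\alpha c+(\alpha^2/2-\alpha Q+s)n}$ for any fixed $s>0$. There are $O(e^{4n})$ cells, and $\alpha Q-\alpha^2/2>4$.
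\end{proof}

\subsection{Proof of Theorem \ref{tech} (i)}
Take $c=0$. Fix $Q'\in(\sqrt8,Q)$, and for $n<T$ define
\[
\mathcal O_n=\big\{\|X_n\|_\infty\le Q'n,\ \|X_n\|_{C^2}\le n\ell_n^{-2}\big\},\qquad \mathcal G_n=\big\{\Psi_j^{3\beta}\le e^{-\vartheta j}\ \text{for all }n\le j<T\big\}.
\]
All limits $n\to\infty$ below are uniform in $\eps$, subject to $T>n$. By Lemma \ref{decay}, $\tP(\mathcal G_n)\to1$. By \eqref{Z} and a Gaussian union bound over the cells, $\tP(\mathcal O_n)\to1$, provided $\sqrt8+C\delta<Q'$.

For large $n$, on $\mathcal O_n$ we have $a_q(n)\le C'ne^{-\beta(Q-Q')n}<1$, so $\chi_n=1$. Therefore
\[
\varpi^\eps_n:=\ind_{\mathcal O_n}\exp\big(\lambda\cR_n+\tfrac{\lambda^2}2\cB_n-\mu\cV_n\big)=\mathcal E_n\mathcal D_n,\qquad \mathcal D_n:=\ind_{\mathcal O_n}e^{\Theta_n-\mu\cV_n}.
\]
Theorem \ref{count} with $S=n$ shows that $\tE[\mathcal D_n^k]\le C'$.

We claim that, in $\tP$-probability,
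\begin{equation}\label{cauchy}
\cV_T-\cV_n\to0,\qquad \|X-X_n\|_{H^{-1}}\to0,\qquad \mathcal D_n/\mathcal D\to1 .
\end{equation}
On $\mathcal G_n$ and for $t\ge n$, we have $\max_q\bar a_q\le Ce^{-\vartheta t/3}$. The $\tP$-drift of $\cV_t$ is then at most $Ce^{-\vartheta t/3}\cV_t$ in absolute value. The derivative of its bracket is at most $C'\sum_qa_q^{2\gamma/\beta}\le C'e^{-\vartheta t}$. Also $\tE[\cV_n]\le C'e^{C\delta n}$. Gronwall's lemma gives the first limit, provided $C\delta<\vartheta/3$.

For the second limit, the Gaussian part of $X-X_n$ tends to $0$ in $H^{-1}$. By \eqref{u}, its drift satisfies $\|\sigma^0_t(u_t+u'_t)\|_{L^2}\le Ce^{-\vartheta t/3}$ on $\mathcal G_n$. The third limit follows from the first and Lemma \ref{error}.

The $L^k$ bounds and \eqref{cauchy} imply
\begin{equation}\label{L1}
\tE|\mathcal D-\mathcal D_n|\to0 .
\end{equation}
Hence, uniformly over $1$-Lipschitz functions $F$ with $|F|\le1$,
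\[
\nu^\eps_{g,\psi}(F)-\E\big[F(\psi+X_n,\cV_n)\,\varpi_n^\eps\big]\to0 .
\]
For fixed $n$, $\varpi^\eps_n$ is bounded uniformly in $\eps$ by Proposition \ref{bounds}. By Proposition \ref{weyl} it converges pointwise to a limit $\varpi_n$. So $(\nu^\eps_{g,\psi})_\eps$ is Cauchy for the bounded Lipschitz distance, and its limit is given by
\begin{equation}\label{formula}
\nu_{g,\psi}(F)=\lim_{n\to\infty}\E\Big[F(\psi+X_n,\cV^0_n)\ind_{\mathcal O_n}\exp\big(\lambda\cR^0_n+\tfrac{\lambda^2}2\cB^0_n-\mu\cV^0_n\big)\Big].
\end{equation}
The event $\mathcal O_n$ may be defined with the norms of $g_0$, and then it does not involve $g,\psi$ or $\rho$. Independence of $\rho$ and Weyl covariance now follow from \eqref{formula} and Proposition \ref{weyl}.

Finally, for fixed $n$, $\mathcal D_n$ is bounded below on $\mathcal O_n$ uniformly in $\eps$. By \eqref{cauchy}, $\liminf_{\eps\to0}\tE[\mathcal D]>0$, so the limit is not zero. \qed

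\subsection{Proof of Theorem \ref{tech} (ii)}
The bound $\nu^\eps_{g,\psi+c}(1)\le C'$ for all $c\in\R$ is contained in \eqref{UI}.

Let $c$ be large and positive, and let $n=\min(T,\lceil\ln c\rceil)$. By \eqref{Z} and Gaussian concentration, $\tP(\inf y_n<c/2)\le C'\exp(-c^2/(C'\ln c))$. On the complementary event there are two cases. If $n<T$, all cells of generation $n$ are bad, so $N_T\ge c^4/C$. If $n=T$, then $\cA_T\ge e^{\gamma c/2}/C$. H\"older's inequality and \eqref{UI} give $\tE[\mathcal D]\le C'e^{-c^{3/2}}$.

Now let $c\le0$. Choose $\alpha'\in(\alpha,8/\gamma)$, and take $k$ in \eqref{UI} so large that $\alpha'(1-1/k)\ge\alpha$. By Lemma \ref{decay}, outside an event of $\tP$-probability at most $C'e^{\alpha'c}$ we have $\Psi^{\alpha'}_n\le e^{-\vartheta n}$ for all $n$. In that case $\|Z_T\|_\infty\le C'$ by \eqref{Z}. Then $\cV^\eps$ is at most $C'e^{\gamma c}$ times the regularized GMC of the Gaussian field $\phi_T-c-Z_T$. The latter is bounded in $L^{\alpha'/\gamma}$. So $\tP(\cV^\eps>v)\le C'e^{\alpha'c}$, and H\"older's inequality concludes the proof. \qed

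\section{Counting the large cells: proof of Theorem \ref{count}}\label{sec:count}

\subsection{Decomposition of the proof}
A cell is large either because the height is large near it or because the Hessian is large. The first possibility costs volume, unless the finer scales bring the field down again, and that costs entropy. The second possibility costs entropy as well. We make this precise through the variational principle for relative entropy.

Condition on $X_0$, so that $\phi_0$ is deterministic. Drop the index $S$ from $N,N',\cA$. For $L>0$ let $\Xi=c_0(N+\min(N',L))-\cA$, which is bounded above. Let $\P'$ be the probability measure proportional to $e^\Xi\,\tP$. Then
\[
\ln\tE[e^\Xi]=\E'[\Xi]-\mathcal H,
\]
where $\mathcal H<\infty$ is the relative entropy of $\P'$ with respect to $\tP$.

The predictable representation property is preserved by an equivalent change of measure, so it holds for $\widetilde W$ under $\tP$. F\"ollmer's entropy formula \cite{Fo,Le} then gives an adapted process $w$ such that $W'=\widetilde W-\int w\,dt$ is an $(\cF_t)$-Brownian motion under $\P'$, and $\mathcal H=\frac12\E'\|w\|^2$, where $\|w\|^2=\int_0^S\|w_t\|_{L^2}^2dt$. Thus
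\[
\phi_t=\phi_0+Y_t+Z_t+I_t,\qquad Y_t=\int_0^t\sigma_s\,dW'_s,\qquad I_t=\int_0^t\sigma_sw_s\,ds .
\]
We shall prove that, for small $\delta$,
\begin{equation}\label{goal}
\E'[N+N']\le C\big(\|\nabla^2\phi_0\|_\infty^2+\E'[\cA]+\mathcal H\big).
\end{equation}
For $c_0\le1/C$ this gives $\ln\tE[e^\Xi]\le Cc_0\|\nabla^2\phi_0\|^2_\infty$. Let $L\to\infty$, decrease $c_0$, and integrate over $X_0$ with Fernique's theorem. This proves Theorem \ref{count}.

\medskip
For $x\in M$, let $\|F\|_{n,x}=\max_{k\le3}\ell_n^k\sup_{B(x,10\ell_n)}|\nabla^kF|$. For $n<S$ define
\[
\eta_n(x)=1+\sup_{t\in[n,n+1]}\|Y_t-Y_n\|_{n,x},\qquad b_n(x)=\int_n^{n+1}\|\dot I_t\|_{n,x}\,dt,
\]
and put $\eta_S=1$. Under $\P'$, the variable $\eta_n(x)$ is independent of $\cF_n$. It has uniform Gaussian tails, as in the proof of Lemma \ref{decay}. We also have the pathwise bounds
\begin{equation}\label{energy}
\sum_{n<S}\int\ell_n^{-4}b_n^2\,dx\le C\|w\|^2,\qquad \|\nabla^2I_S\|_{L^2}^2\le C\|w\|^2 .
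\end{equation}
The first follows from \eqref{sigma} and Cauchy--Schwarz. The second follows from the operator inequality $\int_0^T(\sigma^0_t)^2dt\le C(1+P_{g_0})^{-1}$, elliptic regularity, and the boundedness of $\rho_\eps$ on $H^2$.

Finally, for $n\le S$, set
\[
\tau(y)=\min(1,e^{3\beta y}),\qquad \zeta_n=\sum_{j=0}^ne^{-2j}\eta_{n-j},\qquad \Phi_n=\min\big(\zeta_n^2,\ \zeta_n^5e^{3\beta\eta_n}\tau(y_n)\big),
\]
\[
\mathcal T=\sum_{n\le S}\int\ell_n^{-4}\tau(y_n)\,dx,\qquad \mathcal T'=\sum_{n\le S}\int\ell_n^{-4}\Phi_n\,dx .
\]

\begin{lemma}\label{A}
$\E'[\mathcal T]\le C\big(\E'[\cA]+\mathcal H+\delta\,\E'[N]\big)$.
\end{lemma}

\begin{lemma}\label{B}
$N+N'\le C\big(\mathcal T'+\cA+\|w\|^2+\|\nabla^2\phi_0\|_\infty^2\big)$ almost surely.
\end{lemma}

\begin{lemma}\label{Cc}
$\E'[\mathcal T']\le C\big(\E'[\mathcal T]+\mathcal H\big)$ for small $\delta$.
\end{lemma}

Since $N$ is bounded for fixed $S$, the term $C\delta\,\E'[N]$ can be absorbed when $\delta$ is small. The three lemmas therefore imply \eqref{goal}.

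\subsection{Proof of Lemma \ref{A}}
Fix $x$ and let $\upsilon_t$ be the variance of $Y_t(x)$. By \eqref{sigma} and Proposition \ref{bounds}, $\dot\upsilon_t\ge1/C$ and $\upsilon_t=t+O(1)$. The process $m_t=\exp(\gamma y_t+\gamma Q(t-\upsilon_t))$ satisfies $m_t\asymp e^{\gamma y_t}$ and
\[
dm_t=m_t(\gamma\,d\phi_t-4\,d\upsilon_t).
\]
Let $s=3\beta/\gamma-1$, which lies in $(0,\frac12)$ by \eqref{order}. Define $\Upsilon(m)=m(1+m^s)^{-1/s}\in(0,1)$. Direct differentiation gives
\[
m\Upsilon'=\Upsilon(1-\Upsilon^s),\qquad m^2\Upsilon''=-(1+s)\Upsilon^{1+s}(1-\Upsilon^s).
\]
Since $\beta\gamma<2$, it follows that
\[
4\Upsilon-4m\Upsilon'+\tfrac{\gamma^2}2m^2\Upsilon''\ge(4-\tfrac32\beta\gamma)\Upsilon^{1+s}\ge\Upsilon^{1+s}.
\]
Apply It\^o's formula to $e^{4\upsilon_t}\Upsilon(m_t)$ and integrate over $x$. The initial value is nonnegative, and the final value is at most $C\cA$. Hence
\[
\E'\int_0^S\!\!\int\ell_t^{-4}\Upsilon^{1+s}\,dx\,dt\le C\,\E'[\cA]+C\,\E'\int_0^S\!\!\int\ell_t^{-4}\Upsilon\big(|\dot Z_t|+|\dot I_t|\big)dx\,dt .
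\]
For any $\iota>0$ we have $\Upsilon|\dot I|\le\iota\Upsilon^{1+s}+|\dot I|^2/\iota$. We also have $\Upsilon|\dot Z|\le\delta\Upsilon^{3/2}+\delta|\dot Z/\delta|^3$, and $\iint\ell_t^{-4}|\dot Z/\delta|^3\le CN$ by \eqref{Z}. For small $\iota$ and $\delta$, the terms containing $\Upsilon$ are absorbed by the left side. Since $\Upsilon(m_t)^{1+s}\asymp\tau(y_t)$, we get
\[
\E'\int_0^S\!\!\int\ell_t^{-4}\tau(y_t)\,dx\,dt\le C\big(\E'[\cA]+\mathcal H+\delta\,\E'[N]\big).
\]

It remains to pass to integer times. For large $C$, the event $\{\eta_n\le C\}$ has probability at least $\frac12$, and it is independent of $\cF_n$. On this event, $\tau(y_n)\le C\tau(y_t)+b_n^2$ for all $t\in[n,n+1]$, as one sees by distinguishing $b_n\le1$ from $b_n>1$. So
\[
\E'[\tau(y_n)]\le C\,\E'\int_n^{n+1}\tau(y_t)\,dt+2\,\E'[b_n^2].
\]
We sum over $n<S$ using \eqref{energy}. The term $n=S$ of $\mathcal T$ is at most $\cA$. \qed

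\subsection{Proof of Lemma \ref{B}}
\emph{Step 1: the Hessian of $I$.} For $n<S$, let $\mathcal Y_n$ be the set of points $x$ such that either $b_n(x)>1$, or $\ell_n^2|\nabla^2(\phi_0+I_t)|>1$ somewhere in $[n,n+1]\times B(x,8\ell_n)$. We claim that
\begin{equation}\label{except}
\sum_{n<S}\ell_n^{-4}\,{\rm v}_g(\mathcal Y_n)\le C\big(\|w\|^2+\|\nabla^2\phi_0\|^2_\infty\big).
\end{equation}
Let $\mathsf M$ be the Hardy--Littlewood maximal operator. Fix $x'\in B(x,8\ell_n)$ and a unit $2$-tensor at $x'$. Extend it by radial parallel transport, and multiply it by a bump function of integral one supported in $B(x',\ell_n)$.

Testing $\nabla^2I_t$ against this tensor field gives the corresponding component of $\nabla^2I_t(x')$, up to an error $C\ell_n\sup|\nabla^3I_t|$. In the tested integral, write $I_t=I_S-(I_S-I_t)$ and integrate the second term by parts twice. Since $|I_S-I_t|\le\sum_{j\ge n}b_j$, we obtain
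\[
\ell_n^2|\nabla^2I_t(x')|\le C\ell_n^2\,\mathsf M|\nabla^2I_S|(x)+C\,b^*_n(x),\qquad b_n^*:=\sum_{j\le n}e^{-3(n-j)}b_j+\sum_{j\ge n}\mathsf Mb_j .
\]
By the maximal inequality, $\ell_n^{-2}\|b_n^*\|_{L^2}\le C\sum_je^{-|n-j|}\ell_j^{-2}\|b_j\|_{L^2}$. So $\sum_n\ell_n^{-4}\|b^*_n\|^2_{L^2}\le C\|w\|^2$, and Chebyshev's inequality handles $b_n^*$ and $b_n$. For the remaining terms, note that for any function $F\ge0$,
\[
\sum_n\ell_n^{-4}\,{\rm v}_g\{\ell_n^2F>1\}\le C\|F\|_{L^2}^2 .
\]
Apply this to $F=C(\mathsf M|\nabla^2I_S|+\|\nabla^2\phi_0\|_\infty)$ and use \eqref{energy}. This proves \eqref{except}.

\medskip\noindent\emph{Step 2: the bound on $N$.} By \eqref{except}, the cells with $B(q,4\ell_n)\subset\mathcal Y_n$ contribute an acceptable amount. Consider any other cell $q$, of generation $n$. Then $B(q,4\ell_n)\subset B(x_0,8\ell_n)$ for some $x_0\notin\mathcal Y_n$. Put
\[
\zeta=1+\ell_n^2\sup_{[n,n+1]\times B(q,4\ell_n)}|\nabla^2\phi_t| .
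\]
By \eqref{Z} and the choice of $x_0$, we have $\zeta\le C\zeta_n(x)$ for every $x\in B(q,4\ell_n)$.

Let $x^*$ maximize $y_n$ on the closed ball of radius $3\ell_n$ around $q$. Consider the half of the ball $B(x^*,\ell_n\zeta^{-1/2})$ on which the linear Taylor term of $y_n$ is nonnegative. On this half ball, $y_n\ge y_n(x^*)-1$. For $x$ in it we thus have
\[
a_q\le C\zeta\,e^{\beta\eta_n(x)+\beta y_n(x)},\qquad\text{so that}\qquad \zeta^2\bar a_q^3\le C\Phi_n(x).
\]
The half ball has volume at least $\ell_n^4\zeta^{-2}/C$. Therefore $\bar a_q^3\le C\int_{B(q,4\ell_n)}\ell_n^{-4}\Phi_n\,dx$. These balls have bounded overlap, and the bound on $N$ follows.

\medskip\noindent\emph{Step 3: the bound on $N'$.} We have $\ell_S^2|\Delta\phi_S|\le\xi+C\zeta_S$, where $\xi=\ell_S^2|\Delta(\phi_0+I_S)|$. Since $2\beta<\gamma$,
\[
e^{\beta y_S}\xi\le1+e^{\gamma y_S}+\xi^2,\qquad e^{\beta y_S}\zeta_S\le1+e^{\gamma y_S}+\Phi_S .
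\]
For the second inequality, note that $\Phi_S=\zeta_S^2$ if $y_S\ge0$. If $y_S<0$ and $e^{\beta y_S}\zeta_S\ge1$, then $e^{\beta y_S}\zeta_S\le\min(\zeta_S,\zeta_S^3e^{3\beta y_S})\le\Phi_S$. Now integrate over $\Omega_S$, and use $\ell_S^{-4}{\rm v}_g(\Omega_S)\le CN$ together with \eqref{energy}. \qed

\subsection{Proof of Lemma \ref{Cc}}
The point is that $w$ may depend on $Y$, so $\zeta_n$ and $y_n$ can be strongly correlated. Fix $x$, and put $\xi_j=e^{-3j/2}\eta_{n-j}$ for $1\le j\le n$. Then $\zeta_n\le C\eta_n\max(1,\xi_1,\dots,\xi_n)$. Integrating out $\eta_n$, which is independent of $\cF_n$, gives
\[
\E'[\Phi_n]\le C\,\E'[\tau(y_n)]+C\sum_{j=1}^n\E'\big[\min(\xi_j^2,\ \xi_j^5\tau(y_n))\big].
\]
Let $\Sigma_j=b_{n-j}+\dots+b_{n-1}$. If $\Sigma_j>\eta_{n-j}^{3/2}$, the minimum is at most $\xi_j^3\le e^{-9j/2}\Sigma_j^2$. Otherwise,
\[
y_n-y_{n-j}\le\Delta_j:=2\eta_{n-j}^{3/2}+(Y_n-Y_{n-j+1})-(Q-C\delta)j,
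\]
and so $\tau(y_n)\le(1+e^{3\beta\Delta_j})\tau(y_{n-j})$.

The $\sigma$-field $\cF_{n-j}$ and the variables $\eta_{n-j}$ and $Y_n-Y_{n-j+1}$ are independent. The variable $\eta_{n-j}$ has Gaussian tails, $Y_n-Y_{n-j+1}$ has variance at most $j+C$, and $\frac92\beta^2<3\beta(Q-C\delta)$. Hence
\[
\E'\big[\min(\xi_j^2,\ \xi_j^5\tau(y_n))\big]\le Ce^{-15j/2}\,\E'[\tau(y_{n-j})]+je^{-9j/2}\sum_{i=1}^j\E'[b_{n-i}^2].
\]
Multiply by $\ell_n^{-4}$, which is at most $e^{4j}\ell_{n-i}^{-4}$ for $i\le j$. Then integrate over $x$ and sum over $n$ and $j$. The series in $j$ converge because $9/2>4$, and \eqref{energy} concludes the proof. \qed

\section{Singularity: proof of Theorem \ref{tech} (iii)}\label{sec:sing}

Take $g=g_0$ and $\psi=0$, and work under $\P$. The martingale $\cR^0_t$ is defined for all $t\ge0$, using $\varsigma_t=\ell_t^4$.

\begin{lemma}\label{bracket}
$\langle\cR^0\rangle_\infty=\infty$ almost surely.
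\end{lemma}

\begin{proof}
We have $\frac d{dt}\langle\cR^0\rangle_t=\int f^0_t(z)^2J_t(z)^2dz$, where
\[
J_t(z)=\int\frac{f^0_t(x)}{f^0_t(z)}\big(\beta\sigma^0_t(x,z)p^0_t(x)-\Delta\sigma^0_t(x,z)\big)dx .
\]
Moreover $(f_t^0)^2\asymp e^{\beta^2t}\mathcal M_t$, where $\mathcal M_t(z)=e^{2\beta X_t(z)-2\beta^2G_t(z,z)}$. The mass $\int\mathcal M_t$ converges almost surely to a positive limit. It is enough to prove that
\begin{equation}\label{anti}
\sup_z\E\big[\mathcal M_t(z)\ind_{\{|J_t(z)|\le e^{-\beta^2t/4}\}}\big]\to0 ,
\end{equation}
because then the derivative of the bracket tends to infinity in probability.

Work under the probability measure $\mathcal M_t(z)\P$, in normal coordinates at $z$ dilated by $1/\ell_t$. By \eqref{heat} and the convergence of the rescaled heat kernel, the following hold uniformly in $z$.
\begin{itemize}
\item The field $X_t-X_t(z)$ converges in law in $C^2_{\rm loc}(\R^4)$ to a smooth Gaussian field $\mathsf X$ with at most logarithmic growth. Its centered part has stationary increments, with spectral density proportional to $|\xi|^{-4}e^{-|\xi|^4}$.
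\item The kernel $\ell_t^2\sigma^0_t(\cdot,z)$ converges to a positive multiple $\mathsf s$ of the kernel of $e^{-\Delta^2/2}$. In particular $\mathsf s(0)>0$.
\item The deterministic function $\ell_t^2(p_t^0+\Delta X_t)$ converges to a constant $\mathsf p$, and $h_t(x,x)-h_t(z,z)\to0$.
\end{itemize}
The moments of $f^0_t(x)/f^0_t(z)$ grow polynomially in $d(x,z)/\ell_t$, while $\sigma^0_t$ decays exponentially. So $J_t(z)$ converges in law to
\[
J(\mathsf X)=\int_{\R^4}e^{\beta\mathsf X}\big(\beta\mathsf s\,(\mathsf p-\Delta\mathsf X)-\Delta\mathsf s\big)dv .
\]

We show that $J(\mathsf X)\ne0$ almost surely, which gives \eqref{anti}. Let $\mathsf y(v)=\int(\cos(v\cdot\xi)-1)\rho(\xi)\,d\xi$. This function belongs to the Cameron--Martin space of $\mathsf X$. It has a unique and nondegenerate maximum at $0$, and it tends to $-1$ at infinity. The map $s\mapsto J(\mathsf X+s\mathsf y)$ is real analytic. By Laplace's method it is equivalent to a positive multiple of $1/s$ as $s\to+\infty$; the leading term comes from $-s\beta\,\mathsf s\,\Delta\mathsf y$. Its zeros are therefore isolated. By Fubini's theorem, there is $s$ such that $J(\mathsf X+s\mathsf y)\neq0$ almost surely. The Cameron--Martin theorem transfers this to $s=0$.
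\end{proof}

Consider the martingale $\cB_t+\langle\cR\rangle_t$ of \eqref{mart}. The computation leading to \eqref{u}, now with $\chi=1$, bounds the derivative of its bracket by $C'\sum_qa_q^4$. By Lemma \ref{decay} with $\alpha=4\beta$, it is bounded in $L^2(\P)$, uniformly in $t$ and $\eps$. By Fatou's lemma, $\cB^0_n+\langle\cR^0\rangle_n$ is bounded in $L^2$ as well. For $\lambda\ne0$, Lemma \ref{bracket} gives $\lambda\cR^0_n-\frac{\lambda^2}2\langle\cR^0\rangle_n\to-\infty$. Hence the densities $\varpi_n$ in \eqref{formula} tend to $0$ in probability.

Fix $s>0$ and put $F_n(X)=\P(\varpi_n>s\,|\,X)$, so that $\E[F_n(X)]\to0$. We check that $F_n$ has a version which is continuous on $H^{-1}$. The variable $\varpi_n$ is a function of $X_n$. Given $X$, the field $X_n$ is Gaussian with mean $A_nX$ and covariance $G_n(1-A_n)$. Here $A_n=G_nG^{-1}$ equals $e^{-\ell_n^4P_g}$ on functions of zero mean, and is a number in $(0,1)$ on constants. Thus $A_n$ maps $H^{-1}$ continuously into the Cameron--Martin space of this conditional law, which gives the continuity.

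Write $\nu=\nu_{g_0,0}$. By Theorem \ref{tech} (i) and \eqref{L1}, as $n\to\infty$,
\[
\nu(1-F_n)=\lim_{\eps\to0}\E\big[\ind_{\{\varpi_n\le s\}}e^{\cW^\eps-\mu\cV^\eps}\big]\le\E\big[\ind_{\{\varpi_n\le s\}}\varpi_n\big]+o(1)\le s+o(1).
\]
Any measure dominated both by the marginal of $\nu$ and by the law of $X$ has mass at most $\nu(1-F_n)+\E[F_n(X)]$. Letting $n\to\infty$ and then $s\to0$ shows that it vanishes. \qed

\appendix
\section{Short distance expansions}\label{app}

\begin{proof}[Proof of Lemma \ref{green}]
In geodesic polar coordinates $(r,\theta)$, with $\Ric_\theta=\Ric(\theta,\theta)$ evaluated at the origin, one has $\partial_r\ln\sqrt{\det g}=-\frac r3\Ric_\theta+O(r^2)$. Hence
\[
\Delta\ln r=2r^{-2}-\tfrac13\Ric_\theta+O(r).
\]
Up to errors $O(1/r)$, we also have $\Delta(2r^{-2})=\frac43\Ric_\theta r^{-2}$ and $\Delta\Ric_\theta=(2R_g-8\Ric_\theta)r^{-2}$. All the remainders have expansions in homogeneous terms, so they can be differentiated. Up to $O(1/r)$ we get
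\[
\Delta^2\ln r=(4\Ric_\theta-\tfrac23R_g)r^{-2},\qquad \dv\big((2\Ric-\tfrac23R_g\,g)\nabla\ln r\big)=(\tfrac23R_g-4\Ric_\theta)r^{-2}.
\]
These two terms cancel, so $P_g(-\ln r)=8\pi^2\delta_0+O(1/r)$.

We now use the correspondence between homogeneous expansions of kernels and of symbols \cite[Chapter 7]{Ta}. Since $d^2$ is smooth, $-\ln d$ (cut off away from the diagonal) is the kernel of a classical pseudodifferential operator $\mathsf L$ of order $-4$. The computation above shows that $P_g\mathsf L-8\pi^2$ has order $-3$. Thus $G_g-\mathsf L$ has order $-7$. In dimension four, the kernel of such an operator is $C^2$ and satisfies the stated bounds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dist}]
Let $x=\exp_{x'}v$. The $\hat g$-length of the $g$-geodesic from $x'$ to $x$ is $|v|\int_0^1e^{\omega(\exp_{x'}sv)}ds$. A transverse displacement $n$, vanishing at both ends, changes this length at leading order by $e^\omega\int_0^{|v|}(\frac12|\dot n|^2+\nabla^\perp\omega\cdot n)$. The $\hat g$-geodesic has $\ddot n=\nabla^\perp\omega+O(|v|)$, so the change is $-\frac1{24}e^\omega|\nabla^\perp\omega|^2|v|^3+O(|v|^4)$. Taking logarithms, with all derivatives evaluated at $x'$,
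\[
H(x,x')=\omega+\tfrac12\nabla\omega\cdot v+\tfrac16\nabla^2\omega(v,v)+\tfrac1{24}\big(2(\nabla\omega\cdot v)^2-|\nabla\omega|^2|v|^2\big)+O(|v|^3).
\]
The function $H$ is $C^2$, by Lemma \ref{green} applied to $g$ and to $\hat g$. Its derivatives on the diagonal can therefore be read off this expansion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{moll}]
Take normal coordinates at $x$ and dilate them by $1/d_\eps$. The rescaled metric is within $O(d_\eps^2)$ of the Euclidean metric in $C^\infty_{\rm loc}$.

If $\eps/d_\eps$ is bounded below, the rescaled kernels of $\rho_\eps$ are smooth and within $O(d_\eps^2)$ of the Euclidean ones, with all derivatives. The logarithm of the distance is uniformly within $O(d_\eps^2)$ of its Euclidean counterpart. We let the derivatives act on the kernels. If $\eps/d_\eps$ is small, the two supports are well separated and the comparison of the logarithms holds in $C^4$. We then let the derivatives act on the logarithm. In both cases, scaling back gives the first three estimates. It also gives the one on $\nabla L_\eps$, since $\nabla\Lambda(0)=0$.

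On the diagonal the rescaled metric is $\delta_{ij}-\frac{\eps^2}3R_{ikjl}v^kv^l+O(\eps^3)$. Hence $\eps^2\Delta L_\eps(x,x)$ equals $\Delta\Lambda(0)$, plus $\eps^2$ times a linear function of the curvature tensor at $x$, plus $O(\eps^3)$. This linear function depends only on $\rho$ and is invariant under $O(4)$. It is therefore a multiple of $R_g(x)$.
\end{proof}

\end{document}
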